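# Public-Key Encryption from Hidden Markov Provers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct public-key encryption from any cryptographically hard NP language that has an honest-verifier zero-knowledge argument with a *hidden Markov prover*, that is, a prover who carries only $O(\log n)$ private bits between short stretches of the conversation. The number of rounds and the communication can be arbitrary polynomials. Earlier constructions needed a prover that sends $O(\log^{1/3} n)$ bits, or sends $O(\log n)$ bits and has a special simulator, or is deterministic. Our hypothesis, in the form of an identification scheme, is equivalent to public-key encryption. Relaxing $O(\log n)$ to any $\omega(\log n)$ would derive public-key encryption from exponentially secure pseudorandom generators alone. The construction adapts the polar compression of hidden Markov sources due to Guruswami, Nakkiran and Sudan. It also amplifies weak encryption with correctness $\alpha$ and leakage $\beta$ whenever $\alpha^2-\beta$ is inverse polynomial.

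## 1 Introduction

This paper asks which zero-knowledge protocols are powerful enough to yield public-key encryption. Consider an NP language that is *cryptographically hard*: yes-instances can be sampled together with witnesses, and they are indistinguishable from no-instances. A zero-knowledge protocol for it gives the witness holder an ability that nobody else has, and one would like to turn this into the ability to decrypt. Some restriction on the protocol seems necessary. Pseudorandom generators already give hard languages and zero-knowledge proofs for them [GMW91, Nao91], and they are not expected to give public-key encryption [IR89].

Berman, Degwekar, Rothblum and Vasudevan [BDRV18] found such a restriction. They obtained public-key encryption from an honest-verifier statistical zero-knowledge argument whose efficient prover is very *laconic*: with $r$ rounds and $q$ bits per message, they need $r^2q^3=O(\log n)$. This one hypothesis captures quadratic residuosity, decisional Diffie–Hellman and learning with errors. Liu, Mazor and Pass [LMP24] later allowed $O(\log n)$ bits of prover communication and obtained even witness encryption. They require *special* honest-verifier zero knowledge, where the simulator must work for a prescribed random tape of the verifier. Deterministic provers also lead to witness encryption [FNV17, BC20].

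These results leave open whether logarithmic communication suffices under ordinary honest-verifier zero knowledge. They also say nothing about randomized provers that talk at length. So it has been unclear whether communication is the resource that matters, and where the boundary lies.

**Our Results.** We show that it is enough to bound the prover's *hidden memory*. If the prover retains $O(\log n)$ private bits besides its witness, then public-key encryption exists (Theorem 2.7). This covers provers that send $O(\log n)$ bits, provers that toss $O(\log n)$ coins, and provers that do neither. Zero knowledge may be computational, and the simulator need only produce the messages.

In the language of identification schemes, the condition characterizes public-key encryption (Theorem 2.6). The logarithmic bound cannot be relaxed without basing public-key encryption on exponentially secure pseudorandom generators (Proposition 2.9). We do not obtain witness encryption, and we do not decide whether hardness in $\mathrm{NP}\cap\mathrm{SZK}$ alone suffices.

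The same tool applies to the amplification of weak encryption, studied by Dwork, Naor and Reingold [DNR04]. Holenstein and Renner [HR05] amplify when $\alpha^2>\beta$, but for constant $\alpha<1$ their cost is exponential in $1/(\alpha^2-\beta)$. We make it polynomial (Theorem 2.8).

The proofs build on three earlier works. From Guruswami, Nakkiran and Sudan [GNS18] we take the way to compress a hidden Markov source within $\epsilon$ of its entropy in time $\mathrm{poly}(1/\epsilon)$. From [BDRV18] we take the plan of converting soundness into an entropy gap, and the gap into a key. From Vadhan and Zheng [VZ12] we take the equivalence between hardness of prediction and pseudoentropy. Section 3 explains how these fit together.

## 2 Definitions and Main Results

### 2.1 Notation and Definitions

Logarithms are base 2, and $h_2$ is the binary entropy function. All algorithms receive the security parameter $1^n$. A function is *noticeable* if it is at least $1/\mathrm{poly}(n)$ for all large $n$, and $\mathrm{negl}$ denotes a negligible function.

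Honest algorithms are probabilistic polynomial time (PPT). *Efficient* adversaries are PPT as well. Our reductions are uniform, so all results also hold for polynomial-size adversaries. Real numbers, including coin biases, are computed to within $2^{-n}$, and we suppress the negligible errors this causes.

A *public-key encryption scheme* encrypts one bit and has negligible decryption error over the keys and the encryption coins. No efficient adversary, given the public key and an encryption of a uniform bit, guesses that bit with probability above $1/2+\mathrm{negl}(n)$.

We consider protocols between a prover $P(x,w)$ and a verifier $V(x)$ with private coins $\rho$. Message lengths are fixed in advance, so we may divide a protocol into $T=\mathrm{poly}(n)$ steps. In step $t$ the verifier sends a possibly empty string $v_t$ and the prover answers with one bit $a_t$. We write $\tau$ for the transcript and $\pi_t=(v_1,a_1,\dots,a_{t-1},v_t)$ for the part preceding $a_t$. Provers and simulators are clocked, and their outputs have the right format on every input.

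**Definition 2.1.** A PPT prover is *hidden Markov of width $\sigma$* if the steps are divided in advance into consecutive *epochs* of at most $\sigma$ steps, as follows. The prover begins an epoch with $(x,w)$, the transcript so far, a private state in $\{0,1\}^\sigma$ (initially zero), and a fresh random tape of polynomial length. During the epoch it is unrestricted. It ends the epoch by computing its next state and forgetting all its other private data.

A prover that sends $\sigma$ bits in total has width $\sigma$, with a single epoch. So does a prover that tosses $\sigma$ coins in total, since it can keep them as its state.

**Definition 2.2.** A *simulatable identification scheme* consists of PPT algorithms $(\mathsf{Gen},P,V,\mathsf{Sim})$ and functions $c,s$ with $c-s$ noticeable, such that for $(x,w)\leftarrow\mathsf{Gen}$:

1. $V(x)$ accepts $P(x,w)$ with probability at least $c-\mathrm{negl}$.
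2. $V(x)$ accepts any efficient $P^*(x)$ with probability at most $s+\mathrm{negl}$.
3. If $\tau$ is the honest transcript, then $(x,w,\tau)$ and $(x,w,\mathsf{Sim}(x))$ are computationally indistinguishable.

**Definition 2.3.** An NP language $L$ is *cryptographically hard* if there are PPT samplers $\mathsf{Yes}$ and $\mathsf{No}$ with the following properties. Except with negligible probability, $\mathsf{Yes}$ outputs $x\in L$ together with a witness, and $\mathsf{No}$ outputs $x\notin L$. The two distributions of $x$ are computationally indistinguishable.

Honest-verifier zero knowledge has its usual meaning. It may be statistical, or computational against distinguishers that are given the witness.

Our intermediate object is a variant of the trapdoor pseudoentropy generator of [BDRV18]. A *score* $v\in\mathbb R$ expresses the belief that a bit equals 1 with probability $\varphi(v)=1/(1+2^{-v})$. Its logarithmic loss on the bit $b$ is
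$$\ell(v,b)=\log(1+2^v)-bv .$$

**Definition 2.4.** A *predictor* is an efficient algorithm that outputs a score in $[-n,n]$. Its loss always lies in $[0,n+1]$.

**Definition 2.5.** A *trapdoor source* consists of PPT algorithms
$$(pk,sk)\leftarrow\mathsf{Gen},\qquad (Z,B)\leftarrow\mathsf{Samp}(pk),\qquad Y\leftarrow\mathsf{Hint}(sk,Z),$$
where $B\in\{0,1\}$ and $Y\in\{0,\dots,M\}$ for a polynomial $M=M(n)$. Put $X=(pk,Z)$. The source has *gap* $\delta$ if, for every predictor $F$ and all large $n$,
$$\mathbb E\,\ell(F(X),B)\ \ge\ H(B\mid Y)+\delta(n).$$

### 2.2 Main Theorems

We begin with the characterization.

**Theorem 2.6.** *The following are equivalent.*

1. *Public-key encryption exists.*
2. *There is a simulatable identification scheme with a hidden Markov prover of width $O(\log n)$.*
3. *There is a trapdoor source with noticeable gap.*

The statement about languages is a direct consequence.

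**Theorem 2.7.** *Suppose a cryptographically hard NP language has an honest-verifier zero-knowledge argument in which completeness exceeds the soundness error by a noticeable amount. If the prover is hidden Markov of width $O(\log n)$, then public-key encryption exists. In particular, this holds if the prover is efficient and sends $O(\log n)$ bits, or is efficient and tosses $O(\log n)$ coins.*

**Theorem 2.8.** *Let $\alpha(n),\beta(n)\in[0,1]$. Suppose a bit-encryption scheme decrypts a uniform message correctly with probability at least $(1+\alpha)/2$. Suppose also that no efficient adversary guesses the message with probability above $(1+\beta)/2+\mathrm{negl}$. If $\alpha^2-\beta$ is noticeable, then public-key encryption exists.*

Finally, the width in Theorems 2.6 and 2.7 is best possible in the following sense.

**Proposition 2.9.** *Assume exponentially secure pseudorandom generators exist. Let $\sigma(n)\le n$ be polynomial-time computable with $\sigma(n)=\omega(\log n)$. Then the hypothesis of Theorem 2.7 holds with width $\sigma$ in place of $O(\log n)$.*

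## 3 Overview of our construction

**Keys from a prediction advantage.** Suppose a sender holds independent bits $B_1,\dots,B_N$, and the receiver is less uncertain about each bit than the eavesdropper is, by a margin $\delta$. The sender can publish a compression of the bits that is long enough for the receiver to recover them and too short for the eavesdropper. A hash of the bits is then a key [CK78]. Polar codes implement this idea in the information-theoretic setting [SRR13, LA14].

In cryptography $\delta$ may be as small as $1/\mathrm{poly}(n)$, so the compression must run in time $\mathrm{poly}(1/\delta)$. Exhaustive search over short blocks takes time exponential in a power of $1/\delta$. This is the kind of cost that forces very short messages in [BDRV18].

**Polarization for hidden Markov sources.** The method of [GNS18] writes a source with memory as a matrix whose rows are nearly independent. Given the columns to its left, a column is then nearly a product distribution, and the forward algorithm computes its marginals. A polar code for independent symbols compresses the column, with complexity polynomial in the inverse gap to entropy.

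**Our source and ingredients of analysis.** To someone who knows the witness, the bits of a hidden Markov prover form a hidden Markov source. To someone who does not, they are noticeably harder to predict, because a good predictor would impersonate the prover. Zero knowledge lets a sender generate such bits without the witness.

We therefore take simulated conversations as the rows of the matrix. In each row the sender picks a random column, publishes everything to its left, and keeps the prover's bit in that column. The rest of the row is discarded, since later verifier messages could reveal this bit. If $c-s\ge\Delta$, the receiver's advantage is about $\Delta^2$ over a whole row, and so about $\Delta^2/T$ on the chosen bit. The polynomial convergence of polar codes makes this enough, whatever the polynomial $T$.

**Running the forward algorithm.** Unlike in [GNS18], the transition probabilities are not given. They are defined by a program, and they depend on the entire conversation. We replace the prover by a surrogate that draws its tape from a polynomial-size sample and occasionally answers at random. The forward algorithm is exact for the surrogate. Measured in KL divergence, the errors of the replacement merely add up over the epochs.

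**Security and preprocessing.** We convert any attack into a predictor by gradient descent on the logarithmic loss. This is a direct version of the argument of [VZ12]; see also [TTV09]. The polar code depends on the law of the pair $(B,Y)$, which key generation learns by sampling.

**Organization of the paper.** Section 4 gives the algorithms. Section 5 analyzes them assuming a suitable code, and Section 6 constructs that code. Section 7 proves the main theorems. The appendices contain the forward algorithm, the polarization bound, and the proof of Proposition 2.9.

## 4 Construction

### 4.1 The Trapdoor Source

Fix a simulatable identification scheme whose prover has width $\sigma=O(\log n)$. Fix an inverse polynomial $\Delta$ with $\Delta\le c-s$ for large $n$, and set
$$K=2^{2\sigma},\qquad R=\lceil 16TK/\Delta^2\rceil,\qquad M=\lceil 24T/\Delta^2\rceil .$$
All three are polynomially bounded.

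The *outcome* of an epoch $e$ consists of the prover's bits in that epoch and its next state. There are $K_e\le K$ strings of this format. Let $\omega$ be a list of $R$ independent random tapes for each epoch. In epoch $e$, the *surrogate prover* $P_\omega$ acts as follows:

- With probability $R/(R+K_e)$, it runs $P$ on a tape chosen uniformly from the list for $e$.
- Otherwise, it produces a uniformly random outcome.

> **Algorithm 1: Source from a prover**
>
> $\mathsf{Gen}$: Generate $(x,w)$ as in the identification scheme. Output $pk=x$ and $sk=(x,w)$.
>
> $\mathsf{Samp}(x)$: Draw $\tau\leftarrow\mathsf{Sim}(x)$ and a uniform $J\in[T]$. Output $Z=(J,\pi_J)$ and $B=a_J$.
>
> $\mathsf{Hint}(sk,Z)$: Draw $\omega$. Compute the probability $p$ that $P_\omega(x,w)$ answers 1 after $\pi_J$. Output $Y=\lfloor Mp\rfloor$.

Appendix A computes $p$ exactly in polynomial time.

### 4.2 The Encryption Scheme

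Now fix any trapdoor source with inverse polynomial gap $\delta\le1$. Let $N$ be the least power of two with $N\ge(8n/\delta)^\mu$, where $\mu\ge3$ is the absolute constant of Theorem 6.1. Let
$$G_N=\begin{pmatrix}1&1\\0&1\end{pmatrix}^{\otimes\log N}$$
be the polar transform over $\mathbb F_2$.

A *code* is a pair $(S,\tilde D)$, where $S\subseteq[N]$ and $\tilde D$ is a rational distribution on $\{0,1\}\times\{0,\dots,M\}$. The compression of $\mathbf B\in\mathbb F_2^N$ is $U_S$, where $U=G_N\mathbf B$.

The procedure $\mathsf{Decompress}(U_S,\mathbf Y)$ is successive cancellation. For $i=1,\dots,N$ it copies $U_i$ if $i\in S$. Otherwise it takes the most likely value of $U_i$ under $\tilde D^N$, given $\mathbf Y$ and the values already chosen, with ties going to 0. Finally it inverts $G_N$. The recursion of [Arı09, Arı10] does this in polynomial time.

> **Algorithm 2: Basic encryption scheme**
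>
> *Key generation:* Run $\mathsf{Preprocess}$ (Algorithm 4) to get a code $(S,\tilde D)$. Independently draw $(pk_i,sk_i)\leftarrow\mathsf{Gen}$ for $i\in[N]$. Publish $S$ and all the $pk_i$. Keep the code and all the $sk_i$.
>
> *Encryption of $m$:* Draw $(Z_i,B_i)\leftarrow\mathsf{Samp}(pk_i)$ for $i\in[N]$, and a uniform $r\in\mathbb F_2^N$. Output $\big(Z_1,\dots,Z_N,\ (G_N\mathbf B)_S,\ r,\ \langle r,\mathbf B\rangle+m\big)$.
>
> *Decryption:* Compute $Y_i\leftarrow\mathsf{Hint}(sk_i,Z_i)$, recover $\mathbf B$ with $\mathsf{Decompress}$, and remove the mask $\langle r,\mathbf B\rangle$.

## 5 Analysis

This section proves that Algorithm 1 has a gap, and that Algorithm 2 works whenever preprocessing returns a code of the following kind.

**Definition 5.1.** A code is *$\epsilon$-good* for $(B,Y)$ if both of the following hold.

1. $|S|\le N(H(B\mid Y)+\epsilon)$.
2. On $N$ independent copies of $(B,Y)$, $\mathsf{Decompress}$ recovers $\mathbf B$ with probability at least $9/10$.

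**Theorem 5.2.** *The source of Algorithm 1 has gap $\Delta^2/T$.*

**Theorem 5.3.** *Suppose the source has gap $\delta$, and $\mathsf{Preprocess}$ returns a $(\delta/8)$-good code except with negligible probability. Then Algorithm 2 decrypts each message correctly with probability at least $9/10-\mathrm{negl}$. No efficient adversary guesses a uniform message with probability above $1/2+\mathrm{negl}$.*

### 5.1 Proof Overview

For Theorem 5.2, we compare both the receiver and an arbitrary predictor with the honest prover's own next-bit probabilities. The receiver's loss is nearly as small as the prover's, and the predictor's loss is noticeably larger.

For Theorem 5.3, we first show that encryption is statistically secure if $B$ is replaced by a bit of sufficiently high entropy given $X$. An attack therefore distinguishes $B$ from every such bit. We use this to improve any predictor whose loss is well above $H(B\mid Y)$.

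### 5.2 The Prediction Gap

For any prover $P'$, let $P'(a\mid x,w,\pi_t)$ be the probability that it answers $a$ at step $t$. This is conditioned on its having produced the earlier bits of $\pi_t$ when fed the verifier messages of $\pi_t$. The two parties use independent coins, so an execution $(x,w,\rho,\tau)$ has probability
$$\Pr[x,w]\cdot\Pr[\rho]\cdot\mathbf 1[\tau\text{ is consistent with }V(x;\rho)]\cdot\prod_t P'(a_t\mid x,w,\pi_t).$$

Let $D(P\|P')$ be the KL divergence between the laws of $(x,w,\rho,\tau)$ under $P$ and under $P'$. Let $\mathbb E_{\rm real}$ denote expectation over an honest execution and a uniform $J\in[T]$, and put
$$H_0=\mathbb E_{\rm real}\big[-\log P(a_J\mid x,w,\pi_J)\big].$$
Only the last factor above depends on the prover. Hence
$$\mathbb E_{\rm real}\big[-\log P'(a_J\mid x,w,\pi_J)\big]=H_0+\frac{D(P\|P')}{T}.\tag{1}$$

**Lemma 5.4.** $\mathbb E_\omega\,D(P\|P_\omega)\le\Delta^2/8$.

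*Proof.* Append the prover's states to the execution. This can only increase the divergence.

Fix an extended execution that has positive probability under $P$. For an epoch $e$, run $P$ from the recorded state and past transcript, and feed it the recorded verifier messages. Let $q_e>0$ be the fraction of all tapes on which it produces the recorded outcome. Let $C_e$ be the number of such tapes in the list $\omega$. The surrogate produces this outcome with probability
$$\hat q_e=\frac{R}{R+K_e}\cdot\frac{C_e}{R}+\frac{K_e}{R+K_e}\cdot\frac1{K_e}=\frac{C_e+1}{R+K_e}.$$
The likelihood ratio of the extended execution is $\prod_e q_e/\hat q_e$.

The list $\omega$ is independent of the honest execution, so $C_e$ is binomial with parameters $R$ and $q_e$. Therefore
$$\mathbb E_\omega\frac1{C_e+1}=\frac{1-(1-q_e)^{R+1}}{(R+1)q_e}\le\frac1{(R+1)q_e}.$$
By Jensen's inequality,
$$\mathbb E_\omega\log\frac{q_e}{\hat q_e}\le\log\frac{R+K_e}{R+1}\le\frac{2K}{R}.$$
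Summing over at most $T$ epochs and averaging over the execution gives $2TK/R\le\Delta^2/8$. ∎

The next lemma follows the simulation-based prover argument of [AH91, BDRV18].

**Lemma 5.5.** *For every predictor $F$ and all large $n$,*
$$\mathbb E_{\rm real}\,\ell(F(x,J,\pi_J),a_J)\ge H_0+2\Delta^2/T.$$

*Proof.* Let $P^F$ be the prover that at step $t$ runs $F(x,t,\pi_t)$ with fresh coins, obtains a score $v$, and answers 1 with probability $\varphi(v)$. It is efficient and does not use $w$. Thus $V$ accepts it with probability at most $s+\mathrm{negl}$.

The verifier's decision is a function of $(x,\rho,\tau)$. So the executions with $P$ and with $P^F$ have statistical distance at least $\Delta-\mathrm{negl}$. Pinsker's inequality gives, for large $n$,
$$D(P\|P^F)\ge\tfrac{2}{\ln2}(\Delta-\mathrm{negl})^2\ge2\Delta^2.$$
By convexity of $-\log$, the expected loss of $F$ is at least the left side of (1) for $P'=P^F$. ∎

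*Proof of Theorem 5.2.* Consider any efficiently computable, polynomially bounded, randomized function of $(x,w,\tau)$. Its expectations on real and on simulated transcripts differ negligibly, since a distinguisher can output 1 with probability proportional to its value. Applying this to the loss of $F$, Lemma 5.5 gives
$$\mathbb E\,\ell(F(X),B)\ge H_0+2\Delta^2/T-\mathrm{negl}.\tag{2}$$

For the receiver, define $Q_Y(1)=(Y+1)/(M+2)$ and $Q_Y(0)=1-Q_Y(1)$. Since $Y=\lfloor Mp\rfloor$, we have
$$Q_Y(1)\ge\frac{M}{M+2}\,p\qquad\text{and}\qquad Q_Y(0)\ge\frac{M}{M+2}\,(1-p).$$
Rounding thus adds at most $\log(1+2/M)\le3/M\le\Delta^2/(8T)$ to the loss. By (1) and Lemma 5.4,
$$\mathbb E_{\rm real}[-\log Q_Y(a_J)]\le H_0+\Delta^2/(4T).$$
This loss is efficiently computable given $w$ and is at most $\log(M+2)$. So the bound transfers to simulated transcripts, and
$$H(B\mid Y)\le\mathbb E[-\log Q_Y(B)]\le H_0+\Delta^2/(4T)+\mathrm{negl}.$$
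Subtracting this from (2) leaves at least $\Delta^2/T$ for large $n$. ∎

### 5.3 Security for High-Entropy Bits

We turn to Algorithm 2. Write $h=H(B\mid Y)$ and fix an efficient adversary $A$.

Define $\mathsf{Test}$ on $N$ pairs $(X_i,b_i)$, where $X_i=(pk_i,Z_i)$, as follows. It runs $\mathsf{Preprocess}$ and draws uniform $m$ and $r$. It forms the public key and the ciphertext with $\mathbf b$ in place of $\mathbf B$. It outputs 1 if $A$ guesses $m$, and 0 otherwise. On independent copies of $(X,B)$, its expectation is exactly the success probability of $A$.

For a real function $f$, let $B_f$ be a bit that equals 1 with probability $\varphi(f(X))$ given $X$. Put
$$L(f)=\mathbb E\,\ell(f(X),B),\qquad H_f=\mathbb E\,\ell(f(X),B_f)=H(B_f\mid X).$$

**Lemma 5.6.** *Suppose $f$ has range $[-n,n]$ and $H_f\ge h+\delta/2$. Then on independent copies of $(X,B_f)$, the expectation of $\mathsf{Test}$ is at most $1/2+\mathrm{negl}$. The negligible term does not depend on $f$.*

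*Proof.* The quantity $-\log\Pr[\mathbf b\mid\mathbf X]=\sum_i\ell(f(X_i),b_i)$ is a sum of independent terms in $[0,n+1]$, each of mean $H_f$. Put $k=N(h+3\delta/8)$, and call $\mathbf b$ *heavy* if $\Pr[\mathbf b\mid\mathbf X]>2^{-k}$. Since $N\ge32n(n+1)^2/\delta^2$, Hoeffding's inequality shows that $\mathbf b$ is heavy with probability at most $e^{-n}$.

The code is independent of $(\mathbf X,\mathbf b)$. Except with negligible probability it is good, and then $k-|S|\ge N\delta/4\ge2n$.

Fix such an $S$, and fix $\mathbf X$. The last ciphertext bit is uniform and independent of $(\mathbf b,r)$. So guessing $m$ amounts to guessing $\langle r,\mathbf b\rangle$ from $r$ and $u=(G_N\mathbf b)_S$.

Let $p_u(\mathbf b)=\Pr[\mathbf b\mid\mathbf X]$ if $\mathbf b$ is not heavy and compresses to $u$, and let $p_u(\mathbf b)=0$ otherwise. The best guess succeeds with probability at most
$$\frac12+\frac12\Pr[\text{heavy}\mid\mathbf X]+\frac12\sum_u\mathbb E_r\Big|\sum_{\mathbf b}p_u(\mathbf b)(-1)^{\langle r,\mathbf b\rangle}\Big|.$$
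By Parseval's identity and Cauchy–Schwarz, the sum over $u$ is at most
$$\sum_u\|p_u\|_2\le\Big(2^{|S|}\sum_u\|p_u\|_2^2\Big)^{1/2}\le2^{(|S|-k)/2}\le2^{-n}.$$
Averaging over $\mathbf X$ and $S$ completes the proof. ∎

### 5.4 Proof of Theorem 5.3

The pairs $(B_i,Y_i)$ are independent copies of $(B,Y)$ and are independent of the code. Correctness therefore follows from Definition 5.1.

For security, suppose $A$ succeeds with probability at least $1/2+a$ for infinitely many $n$, where $a$ is an inverse polynomial. From now on $n$ is a large member of this infinite set. Put
$$\xi=\frac a{4N},\qquad\theta=\min\Big\{\frac{\delta^2}{8n^2},\ \frac{\xi^2}2\Big\}.$$

Given a function $f$, we sample a *direction* $g$ as follows. Choose $j\in[N]$ uniformly. Fix the inputs of $\mathsf{Test}$ before position $j$ to samples of $(X,B)$, and those after position $j$ to samples of $(X,B_f)$. Fix its coins at random. What remains is a Boolean function $\Theta(X,b)$ of the $j$th input. Set
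$$g(X)=\Theta(X,1)-\Theta(X,0)\in\{-1,0,1\}.$$
Let $\mathrm{clip}$ denote rounding to the nearest point of $[-n,n]$.

**Claim 5.7.** *Suppose $f$ has range $[-n,n]$ and $L(f)\ge h+3\delta/4$. Then at least one of the following holds.*

1. $L\big((1-\delta/n^2)f\big)\le L(f)-\theta$.
2. *With probability at least $\xi$ over $g$, we have $L(\mathrm{clip}(f+\xi g))\le L(f)-\theta$.*

*Proof.* The first derivative of $\ell(v,b)$ in $v$ is $\varphi(v)-b$, and the second is at most $1/4$. So for every bounded function $d$,
$$L(f+d)\le L(f)+\mathbb E\big[(\varphi(f(X))-B)\,d(X)\big]+\tfrac18\,\mathbb E\,d(X)^2.\tag{3}$$

Suppose first that $H_f<h+\delta/2$. Then
$$\mathbb E\big[(\varphi(f(X))-B)f(X)\big]=L(f)-H_f>\delta/4.$$
Taking $d=-(\delta/n^2)f$ in (3) lowers the loss by at least $\delta^2/(4n^2)-\delta^2/(8n^2)\ge\theta$.

Now suppose that $H_f\ge h+\delta/2$. By Lemma 5.6, the expectation of $\mathsf{Test}$ on copies of $(X,B)$ exceeds its expectation on copies of $(X,B_f)$ by at least $a/2$. Consider the quantity
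$$\mathbb E\big[\Theta(X,B)-\Theta(X,B_f)\big]=\mathbb E\big[(B-\varphi(f(X)))\,g(X)\big].$$
Telescoping over $j$ shows that its mean over the choice of $g$ is at least $a/(2N)=2\xi$. It never exceeds 1, so it is at least $\xi$ with probability at least $\xi$.

For such a $g$, taking $d=\xi g$ in (3) lowers the loss by at least $7\xi^2/8$. Clipping raises the loss pointwise by at most $\log(1+2^{-n})\le2^{1-n}$. The net decrease is at least $\xi^2/2\ge\theta$. ∎

> **Algorithm 3: Predictor from an attack**
>
> Start with $f=0$, and repeat the following $\lceil2/\theta\rceil+1$ times.
>
> 1. List the candidates $f$, $(1-\delta/n^2)f$, and $\mathrm{clip}(f+\xi g)$ for $\lceil n/\xi\rceil$ independent directions $g$.
> 2. Using fresh samples of $(X,B)$, estimate each candidate's loss to within $\theta/4$, with failure probability $e^{-n}$.
> 3. Replace $f$ by the candidate with the smallest estimate.
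>
> On input $X$, output $f(X)$.

This algorithm is efficient. Losses are bounded by $n+1$, so polynomially many samples suffice in step 2. A direction is described by sampled values and coins, and does not contain the description of $f$. Hence the description and evaluation time of $f$ grow only additively from round to round.

Except with negligible probability, all estimates are accurate and every round to which Claim 5.7 applies lists an improving candidate. In that event:

- A round that starts with $L(f)\ge h+3\delta/4$ lowers the loss by at least $\theta/2$.
- Any other round raises it by at most $\theta/2$.

The loss starts at 1 and is never negative, so at some point it is below $h+3\delta/4$. From then on it stays below $h+3\delta/4+\theta/2\le h+7\delta/8$. The expected loss of Algorithm 3 is therefore at most $h+7\delta/8+\mathrm{negl}<h+\delta$ for infinitely many $n$. This contradicts the gap. ∎

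## 6 Preprocessing

We now construct good codes. The law of $(B,Y)$ changes with $n$ and is available only through samples, so we need bounds that are uniform over all laws.

**Theorem 6.1.** *There is an absolute constant $\mu\ge3$ with the following property. Let $M\le\mathrm{poly}(n)$, let $0<\epsilon\le1$, and let $N\ge(n/\epsilon)^\mu$ be a power of two with $N\le\mathrm{poly}(n)$. Given samples from any law $D$ of $(B,Y)$, Algorithm 4 runs in polynomial time and returns an $\epsilon$-good code except with negligible probability.*

The proof uses the polynomial speed of polarization [GX15, HAU14, BGNRS18]. Appendix B derives the following uniform version.

**Lemma 6.2.** *There are absolute constants $c_0>0$ and $N_0$ such that the following holds for every finitely supported law of $(B,Y)$ and every power of two $N\ge N_0$. Take $N$ independent copies and put $U=G_N\mathbf B$. Let $e_i$ be the error probability of the best guess for $U_i$ given $(U_{<i},\mathbf Y)$. Then at most $N(H(B\mid Y)+N^{-c_0})$ indices have $e_i>2^{-c_0\log^2N}$.*

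> **Algorithm 4: Preprocess**
>
> 1. Put $\eta=1/(N^2(M+1))$. Let $\tilde D$ be the empirical distribution of $\lceil2n(M+1)^2/\eta^2\rceil$ samples of $(B,Y)$, each generated with fresh keys.
> 2. Perform $20nN$ independent trials. In each, draw $(\mathbf B,\mathbf Y)$ from $\tilde D^N$. For every $i$, compute the most likely value of $U_i$ under $\tilde D^N$, given the true $U_{<i}$ and $\mathbf Y$.
> 3. Let $S$ be the set of indices guessed wrongly in at least one trial. Return $(S,\tilde D)$.

*Proof of Theorem 6.1.* Take $\mu=\max\{3,1/c_0\}$. Apply Hoeffding's inequality to each of the $2(M+1)$ cells. This gives $\|D-\tilde D\|_1\le\eta$ except with probability $4(M+1)e^{-n}$. Fix such a $\tilde D$, and let the $e_i$ refer to $\tilde D$.

Two distributions on a set $\Sigma$ at $L_1$ distance at most $\eta\le1/4$ have entropies within $\eta\log(|\Sigma|/\eta)$ of each other [CT06, Theorem 17.3.3]. For both $(B,Y)$ and $Y$, this bound is at most $2/N$. So the values of $H(B\mid Y)$ under $D$ and $\tilde D$ differ by at most $4/N$.

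*Size.* The probability that some index with $e_i\le2^{-c_0\log^2N}$ enters $S$ is at most $20nN^2\,2^{-c_0\log^2N}$. This is negligible because $N\ge n$. If no such index enters, Lemma 6.2 gives, for large $n$,
$$|S|/N\le H(B\mid Y)+4/N+N^{-c_0}\le H(B\mid Y)+\epsilon .$$

*Error.* The probability that some index with $e_i\ge1/(20N)$ stays out of $S$ is at most $Ne^{-n}$. Suppose none does. The first mistake of $\mathsf{Decompress}$ is made with all earlier values correct. So under $\tilde D^N$ it fails with probability at most $\sum_{i\notin S}e_i\le1/20$. Replacing $\tilde D^N$ by $D^N$ adds at most $N\eta\le1/20$. ∎

## 7 Proofs of Theorems 2.6, 2.7 and 2.8

*Proof of Theorem 2.6.* To see that 1 implies 2, let $(x,w)$ be a key pair. The verifier encrypts a uniform bit, the prover decrypts it, and the verifier accepts if the answer is correct. Here $c=1$, $s=1/2$, and the width is 1. The simulator outputs an encryption of a uniform bit followed by that bit, which differs from the real transcript only when decryption errs.

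That 2 implies 3 is Theorem 5.2.

Finally assume 3, and take the gap $\delta$ to be an inverse polynomial. By Theorem 6.1 with $\epsilon=\delta/8$ and Theorem 5.3, Algorithm 2 is secure and is correct with probability at least $9/10-\mathrm{negl}$. Encrypt the message under $n$ independent keys of this scheme and decrypt by majority. The error becomes $e^{-\Omega(n)}$, and the standard hybrid argument preserves security. ∎

*Proof of Theorem 2.7.* Use $\mathsf{Yes}$ as $\mathsf{Gen}$. Items 1 and 3 of Definition 2.2 follow from completeness and zero knowledge. For item 2, soundness bounds the success of an efficient $P^*$ on $\mathsf{No}$ instances by $s+\mathrm{negl}$. Running $P^*$ against $V$ is an efficient test of $x$, so the same bound holds on $\mathsf{Yes}$ instances. Now apply Theorem 2.6. ∎

*Proof of Theorem 2.8.* Let $\gamma\le\alpha^2-\beta$ be an inverse polynomial, and put $\lambda=\gamma/2$. Following [HR05], we add noise to the sender's bit.

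Define a trapdoor source with the keys of the weak scheme. $\mathsf{Samp}$ encrypts a uniform bit $m$ to obtain $Z$. It sets $B=m$ with probability $(1+\lambda)/2$, and $B=1-m$ otherwise. $\mathsf{Hint}$ decrypts $Z$. Write
$$\kappa(u)=1-h_2\Big(\frac{1-u}2\Big)=\frac1{2\ln2}\sum_{j\ge1}\frac{u^{2j}}{j(2j-1)},$$
so that $u^2\le2\ln2\cdot\kappa(u)\le u^2+u^4$ on $[0,1]$. Since $\Pr[B\ne Y]\le(1-\alpha\lambda)/2$, we have
$$H(B\mid Y)\le1-\kappa(\alpha\lambda).$$

Now consider any predictor, and write its belief as $\varphi(F(X))=(1+u)/2$. Let $\chi=2m-1$. Averaged over the noise, its loss is $1-\Gamma(u,\chi)$, where
$$\Gamma(u,\chi)=\tfrac{1+\lambda\chi}2\log(1+u)+\tfrac{1-\lambda\chi}2\log(1-u).$$
This function is concave in $u$, vanishes at $u=0$, and attains its maximum $\kappa(\lambda)$ at $u=\lambda\chi$. So rounding $u$ to the nearest $u'\in[-\lambda,\lambda]$ cannot decrease it, and
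$$g=\mathrm{sign}(u')\,\Gamma(|u'|,1)/\kappa(\lambda)$$
lies in $[-1,1]$. We also have $\Gamma(-u,-\chi)=\Gamma(u,\chi)$ and $\Gamma(u,1)+\Gamma(u,-1)=\log(1-u^2)\le0$. Together these give
$$\Gamma(u,\chi)\le\kappa(\lambda)\,\chi g .$$

The adversary that guesses $m=1$ with probability $(1+g)/2$ succeeds with probability $(1+\mathbb E[\chi g])/2$. Hence $\mathbb E[\chi g]\le\beta+\mathrm{negl}$. For large $n$, the predictor's loss therefore exceeds $H(B\mid Y)$ by at least
$$\kappa(\alpha\lambda)-\beta\kappa(\lambda)-\mathrm{negl}\ \ge\ \frac{\lambda^2(\gamma-\lambda^2)}{2\ln2}-\mathrm{negl}\ \ge\ \frac{\gamma^3}8.$$
Now apply Theorem 2.6. ∎

## References

- [AH91] W. Aiello and J. Håstad. Statistical zero-knowledge languages can be recognized in two rounds. *JCSS*, 1991.
- [Arı09] E. Arıkan. Channel polarization: a method for constructing capacity-achieving codes for symmetric binary-input memoryless channels. *IEEE Trans. Inf. Theory*, 2009.
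- [Arı10] E. Arıkan. Source polarization. ISIT 2010.
- [BC20] N. Bitansky and A. R. Choudhuri. Characterizing deterministic-prover zero knowledge. TCC 2020.
- [BDRV18] I. Berman, A. Degwekar, R. D. Rothblum and P. N. Vasudevan. From laconic zero-knowledge to public-key cryptography. CRYPTO 2018.
- [BGNRS18] J. Błasiok, V. Guruswami, P. Nakkiran, A. Rudra and M. Sudan. General strong polarization. STOC 2018.
- [CK78] I. Csiszár and J. Körner. Broadcast channels with confidential messages. *IEEE Trans. Inf. Theory*, 1978.
- [CT06] T. Cover and J. Thomas. *Elements of Information Theory*, 2nd edition. Wiley, 2006.
- [DNR04] C. Dwork, M. Naor and O. Reingold. Immunizing encryption schemes from decryption errors. EUROCRYPT 2004.
- [FNV17] A. Faonio, J. B. Nielsen and D. Venturi. Predictable arguments of knowledge. PKC 2017.
- [GMW91] O. Goldreich, S. Micali and A. Wigderson. Proofs that yield nothing but their validity. *JACM*, 1991.
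- [GNS18] V. Guruswami, P. Nakkiran and M. Sudan. Algorithmic polarization for hidden Markov models. arXiv:1810.01969.
- [GX15] V. Guruswami and P. Xia. Polar codes: speed of polarization and polynomial gap to capacity. *IEEE Trans. Inf. Theory*, 2015.
- [HAU14] S. H. Hassani, K. Alishahi and R. Urbanke. Finite-length scaling for polar codes. *IEEE Trans. Inf. Theory*, 2014.
- [HR05] T. Holenstein and R. Renner. One-way secret-key agreement and applications to circuit polarization and immunization of public-key encryption. CRYPTO 2005.
- [IR89] R. Impagliazzo and S. Rudich. Limits on the provable consequences of one-way permutations. STOC 1989.
- [LA14] J. Liu and E. Abbe. Polynomial complexity of polar codes for non-binary alphabets, key agreement and Slepian–Wolf coding. arXiv:1405.0776.
- [LMP24] Y. Liu, N. Mazor and R. Pass. On witness encryption and laconic zero-knowledge arguments. IACR ePrint 2024/1932.
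- [Nao91] M. Naor. Bit commitment using pseudorandomness. *J. Cryptology*, 1991.
- [SRR13] D. Sutter, J. M. Renes and R. Renner. Efficient one-way secret-key agreement and private channel coding via polarization. ASIACRYPT 2013.
- [TTV09] L. Trevisan, M. Tulsiani and S. Vadhan. Regularity, boosting, and efficiently simulating every high-entropy distribution. CCC 2009.
- [VZ12] S. Vadhan and C. J. Zheng. Characterizing pseudoentropy and simplifying pseudorandom generator constructions. STOC 2012.

## Appendix A: Forward Algorithm for the Surrogate

Fix $x,w,\omega$ and $\pi_J$. For a state $\mathsf{st}$, let $W_e(\mathsf{st})$ be the probability that $P_\omega$, fed the recorded verifier messages, sends the recorded bits through epoch $e$ and ends in state $\mathsf{st}$. The vector $W_0$ is the point mass on the zero state, and
$$W_e(\mathsf{st}')=\sum_{\mathsf{st}}W_{e-1}(\mathsf{st})\,\frac{C_e(\mathsf{st},\mathsf{st}')+1}{R+K_e}.$$
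Here $C_e(\mathsf{st},\mathsf{st}')$ counts the listed tapes on which $P$, started in $\mathsf{st}$, reproduces the bits of epoch $e$ and moves to $\mathsf{st}'$.

Suppose step $J$ is the $j$th step of epoch $e$. Let $C(\mathsf{st},b)$ count the listed tapes on which $P$, started in $\mathsf{st}$, reproduces the first $j-1$ bits of this epoch and then sends $b$. Put
$$w_b=\sum_{\mathsf{st}}W_{e-1}(\mathsf{st})\,\frac{C(\mathsf{st},b)+2^{-j}K_e}{R+K_e}.$$
Then $p=w_1/(w_0+w_1)$. Both $w_0$ and $w_1$ are positive, so $p$ is defined on every transcript, simulated or real. The computation runs $P$ on at most $T2^\sigma R$ epochs and handles rationals of polynomial length.

## Appendix B: Uniform Polarization

We prove Lemma 6.2 by the potential method of [GX15, HAU14].

**Setup.** Let $z(y)=2\sqrt{p_y(1-p_y)}$, where $p_y=\Pr[B=1\mid Y=y]$, and let $z=\mathbb E\,z(Y)$. The best guess for $B$ errs with probability at most $z$. Since $h_2(p)\ge4p(1-p)$, we also have $H(B\mid Y)\ge z^2$.

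From two independent copies of $(B,Y)$, form the pairs
$$(B_1+B_2\mid Y_1,Y_2)\qquad\text{and}\qquad(B_2\mid B_1+B_2,Y_1,Y_2),$$
with parameters $z^-$ and $z^+$. Their conditional entropies average to $H(B\mid Y)$. Expanding the definition gives $z^+=z^2$ and
$$z^-=\mathbb E\sqrt{a^2+b^2-a^2b^2},\qquad a=z(Y_1),\quad b=z(Y_2).$$
The square root is convex in each of $a$ and $b$, and it is at most $a+b-ab$. Therefore
$$z\sqrt{2-z^2}\le z^-\le2z-z^2 .$$

Let $N=2^t$. For uniform $i$, the pair $(U_i\mid U_{<i},\mathbf Y)$ is obtained by applying $t$ of these two operations, each chosen by a fair coin [Arı09, Arı10]. Let $z_0,\dots,z_t$ be the resulting parameters.

**Contraction.** Put $\Phi(z)=\sqrt{z(1-z)}$. We have
$$1-z\sqrt{2-z^2}=\frac{(1-z^2)^2}{1+z\sqrt{2-z^2}}\le(1-z)(1-z^2).$$
It follows that $\Phi(z^+)+\Phi(z^-)\le\Phi(z)\,\psi(z)$, where
$$\psi(z)=\sqrt{z(1+z)}+\sqrt{(2-z)(1-z^2)}.$$
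The two radicands sum to $2-z^2(1-z)$, so $\psi<2$ on $(0,1)$ by Cauchy–Schwarz. Also $\psi(0)=\psi(1)=\sqrt2$. By continuity, $\Lambda=\frac12\max_{[0,1]}\psi<1$. Hence $\mathbb E\,\Phi(z_j)\le\Lambda^j/2$ for all $j$.

**Two stages.** Fix $\nu\in(0,1)$ with $\Lambda^{1-\nu}2^\nu<1$. Put $r=\lfloor\nu t\rfloor$ and $\zeta=4^{-r}$, and assume $r\ge1$. By Markov's inequality,
$$\Pr[\zeta<z_{t-r}<1-\zeta]\le\Lambda^{t-r}2^r .$$
The mean conditional entropy is preserved at each step, so $(1-\zeta)^2\Pr[z_{t-r}\ge1-\zeta]\le H(B\mid Y)$. This gives
$$\Pr[z_{t-r}\ge1-\zeta]\le H(B\mid Y)+2\zeta .$$

Suppose instead that $z_{t-r}\le\zeta$. Each step at most doubles the parameter, so it stays at most $2^{-r}$ during the last $r$ steps. Each squaring step then multiplies it by at most $2^{-r}$. By Hoeffding's inequality there are at least $r/3$ squaring steps except with probability $e^{-r/18}$, and in that case $z_t\le2^{-r^2/3}$. Altogether,
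$$\Pr\big[z_t>2^{-r^2/3}\big]\le H(B\mid Y)+2\cdot4^{-r}+\Lambda^{t-r}2^r+e^{-r/18}.$$
For a small absolute constant $c_0$ and all large $t$, the last three terms total at most $2^{-c_0t}$, and $r^2/3\ge c_0t^2$. ∎

## Appendix C: Connection to Pseudorandom Generators

We prove Proposition 2.9. Call a length-doubling generator *exponentially secure* if, for some $\nu>0$ and all large seed lengths $k$, circuits of size $2^{\nu k}$ distinguish its output from uniform with advantage at most $2^{-\nu k}$.

The image of such a generator is a cryptographically hard language: $\mathsf{Yes}$ outputs the image of a uniform $n$-bit seed together with the seed, and $\mathsf{No}$ outputs a uniform string of length $2n$. By [GMW91, Nao91], this language has a computational zero-knowledge proof with an efficient prover, perfect completeness and negligible soundness error.

Now iterate the generator on a seed of length $\sigma(n)$ until it fills the prover's random tape. Since $2^{\nu\sigma(n)}$ is superpolynomial, a hybrid argument shows that this tape is pseudorandom for all circuits of size $\mathrm{poly}(n)$. Using it changes neither completeness nor soundness. The verifier's view stays indistinguishable from the original view even given $(x,w)$, so the same simulator works. The new prover tosses $\sigma$ coins and therefore has width $\sigma$. ∎

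Thus extending Theorem 2.7 to any such superlogarithmic width would construct public-key encryption from exponentially secure pseudorandom generators alone.
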